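\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\head}[1]{\bigskip\begin{center}{\bf #1}\end{center}\nopagebreak}
\newcommand{\pp}{\medskip\noindent}
\newcommand{\Proof}{\medskip\noindent{\sl Proof.}\ \ }
\newcommand{\ee}{\hfill$\Box$}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\E}{{\bf E}}
\newcommand{\KL}{{\cal K}}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\g}{{\mathfrak g}}

\begin{document}

\begin{center}
{\Large Diagonal lattices in products of semisimple groups

\medskip

and their discrete overgroups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\head{Introduction}

\noindent In higher rank, a single well placed subgroup can force a discrete group to have finite covolume. The best understood instance is that of a Zariski dense discrete group containing an irreducible lattice of a horospherical subgroup; such a group is an arithmetic lattice (Benoist and Miquel \cite{BM}). Nori asked for which other subgroups this persists ({\sl cf.} Chatterji and Venkataramana \cite{CV}). It does not persist for all simple subgroups of higher rank (Danciger, Gu\'eritaud and Kassel \cite{DGK}).

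For a product $G\times G$ of semisimple groups, this matter meets a second one. All known discrete subgroups of $G\times G$ that are {\sl irreducible} are lattices, and it is an open problem whether there are others ({\sl cf.} \cite{BFML}). An obvious way to look for one is to take a lattice $\Sigma$ in $G$, to embed it by the diagonal map $\Delta:G\to G\times G$, and to adjoin further elements. Dey and Hurtado (\cite{DH}, \S 1.2) ask whether every irreducible discrete group so obtained is a lattice; for $PSL(2,\R)$ they trace the question to \cite{BM}, Question 6.12. Some hypothesis of irreducibility is needed. Indeed, for a normal subgroup $N$ of $\Sigma$, the fibre product
$$\Sigma_N=\{(\sigma,\tau)\in\Sigma\times\Sigma\ :\ \sigma^{-1}\tau\in N\}$$
contains $\Delta(\Sigma)$, and in rank one it can be Zariski dense of infinite covolume ({\sl cf.} Bass and Lubotzky \cite{BL}).

Venkataramana (\cite{V1}, \cite{V2}) proved superrigidity for such overgroups in higher rank, and showed in some cases that they are lattices, {\sl e.g.}, for the groups between $PSL(2,\Z)$ and $PSL(2,\Z[\sqrt2])$. Dey and Hurtado settled the case $\Sigma=PSL(2,\Z)$. For general $\Sigma$ they showed that a Zariski dense overgroup inherits algebraicity and integrality from $\Sigma$, and that it does not have $\Delta(\Sigma)$ as a free factor. We answer their question for every $G$, simple or not, and for every $\Sigma$, uniform or not:

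\pp{\bf Theorem.}\ \ {\sl Let $G$ be a connected semisimple real Lie group with trivial centre and without compact factors, let $\Sigma$ be a lattice in $G$, and let $\Gamma$ be a discrete subgroup of $G\times G$ containing $\Delta(\Sigma)$.

(i) If one of the two projections of $\Gamma$ to $G$ has dense image, then $\Gamma$ is a lattice in $G\times G$.

(ii) If $\Sigma$ is irreducible and $\Gamma$ is not a lattice, then $\Gamma$ contains $\Sigma_N$ with finite index, for a normal subgroup $N$ of infinite index in $\Sigma$. If $G$ has real rank at least two, then $N=\{1\}$.}

\pp{\bf Remark.}\ \ Compact factors can be allowed in (i), since dividing them out affects neither discreteness nor the finiteness of the covolume.

\medskip

The proof uses no unipotent elements. It studies a random walk on $X=\Gamma\backslash(G\times G)$, started on the finite volume orbit of the diagonal. Every point of $X$ can be written as $x(z,w)=\Gamma(h,hw)$, with $z=\Sigma h\in\Sigma\backslash G$ and $w\in G$. We take $z$ uniformly distributed and let $w$ perform the walk. An element of $\Gamma$ off the diagonal allows one to alter the path of $w$ at any step without moving its end point in $X$. As a result, a function on $X$ cannot depend mainly on $w$. The precise statement, with the measures $\mu',\mu''$ of (1.3), is as follows:

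\pp{\bf Proposition 1.}\ \ {\sl Let $G=G'\times G''$ with $G'$ simple and $G''$ possibly trivial. Suppose that $\gamma_1^{-1}\gamma_2$ has a non-trivial component in $G'$ for some $(\gamma_1,\gamma_2)\in\Gamma$. Let $z\in\Sigma\backslash G$, $w_n\in G'$ and $b\in G''$ be independent, with $z$ uniform, $w_n$ of law $\mu'^{*n}$ and $b$ of law $\mu''$. There is a constant $C$ such that, for all $n$ and all bounded Borel functions $f$ on $X$,
$$\Var f(x(z,w_nb))\le C\;\E\Big[\Var\big(f(x(z,w_nb))\ \big|\ w_n\big)\Big]\qquad\mbox{\rm(\S 2).}$$}

It remains to control the dependence on $z$, and there are two quite different ways of doing so. If $G$ has several simple factors, we walk in one of them and use the spectral gap of the others on $\Sigma\backslash G$. An entropy argument then shows that the walk does not escape. Here no density assumption is required:

\pp{\bf Proposition 2.}\ \ {\sl If $G$ is not simple, $\Sigma$ is irreducible and $\Gamma\not\subset\Delta(G)$, then $\Gamma$ is a lattice} (\S 3).

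\medskip

If $G$ is simple, we first prove that $\Gamma$ has algebraic traces (\S 4), and then apply the local spectral gap theorem of Boutonnet, Ioana and Salehi Golsefidy \cite{BISG} to its first projection:

\pp{\bf Proposition 3.}\ \ {\sl If $G$ is simple and the first projection of $\Gamma$ is dense, then $\Gamma$ is a lattice} (\S 5).

\medskip

The theorem follows from these two cases (\S 6). It has the following consequence for arithmetic groups, in which the algebraic group is allowed to be anisotropic:

\pp{\bf Proposition 4.}\ \ {\sl Let $K/k$ be a quadratic extension of number fields in which all archimedean places split. Let ${\bf H}\subset GL_n$ be an absolutely simple adjoint group over $k$ with ${\bf H}(k\otimes\R)$ non-compact. Then every group between ${\bf H}({\cal O}_k)$ and ${\bf H}({\cal O}_K)$ is commensurable with one of the two} (\S 6).

\medskip

Some of the ingredients are adaptations of known ideas. The splitting of a variance along the steps of a walk is the method behind the inequality of Efron and Stein \cite{ES}, and our use of mutual information is modelled on Kaimanovich and Vershik \cite{KV}. Applied to $\Sigma_N$, proposition 2 gives back Margulis's normal subgroup theorem for non-simple $G$; a spectral gap for products was used to that end by Bader, Gelander and Levit \cite{BGL}. Lemma (4.2) is due to Dey and Hurtado, after \cite{CV}, and lemma (4.3) follows the usual pattern of superrigidity proofs ({\sl cf.} \cite{Mar}, \cite{BF}).

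Whether $G\times G$ has any irreducible discrete subgroup of infinite covolume is not decided here. Two narrower questions are the following.

\pp{\bf Question 1} (more factors).\ \ Is an irreducible discrete subgroup of $G\times G\times G$ that contains a diagonal lattice always a lattice?

\pp{\bf Question 2} (positive characteristic).\ \ Does proposition 3 hold for $PSL(2,{\bf F}_q((t)))$?

\head{1. The quotient space and its measures}

\noindent(1.1) Throughout, $G,\Sigma,\Gamma$ are as in the theorem. Elements of $\Gamma$ are written $\gamma=(\gamma_1,\gamma_2)$, and $\Gamma_1,\Gamma_2$ are the two projections of $\Gamma$. The group $G\times G$ acts on $X=\Gamma\backslash(G\times G)$ from the right, preserving Haar measure, and $\pi$ denotes its representation on $L^2(X)$. Let $Z=\Sigma\backslash G$, with its invariant probability measure $dz$. The letter $C$ stands for positive constants that may change from line to line. They never depend on the functions or on the numbers of steps under consideration.

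For $z=\Sigma h$ and $w\in G$ put $x(z,w)=\Gamma(h,hw)$. The map $x:Z\times G\to X$ is a covering, and
$$x(z,w)\cdot(a,b)=x(za,\,a^{-1}wb).\eqno(1.1.1)$$
For a probability measure $\lambda$ on $G$, let $m_\lambda$ be the image of $dz\times\lambda$ under $x$. It is absolutely continuous if $\lambda$ is, and $m_\lambda\cdot(a,b)=m_{a^{-1}\lambda b}$ by (1.1.1).

For $\gamma\in\Gamma$ and $h\in G$ put $c_\gamma(h)=h^{-1}\gamma_1^{-1}\gamma_2h$. Then for all $a,b\in G$,
$$\Gamma(ha,hb)=\Gamma(\gamma_1h\,a,\ \gamma_1h\,c_\gamma(h)\,b).\eqno(1.1.2)$$

\pp{\bf (1.2) Lemma.}\ \ {\sl Suppose that $\Sigma$ is irreducible. If $\gamma\in\Gamma$ and $\gamma_1\ne\gamma_2$, then $\gamma_1^{-1}\gamma_2$ has a non-trivial component in every simple factor of $G$.}

\Proof If $\Sigma h_n$ leaves every compact subset of $Z$, there are $\sigma_n\in\Sigma-\{1\}$ with $h_n^{-1}\sigma_nh_n\to1$ (\cite{Rag}, 1.12). As $\Gamma$ is discrete, $\Gamma(h_n,h_n)$ then leaves every compact subset of $X$. Hence $\Gamma\Delta(G)$ is closed. Its image in $(G\times G)/\Delta(G)\cong G$ is the set $D=\{\gamma_1^{-1}\gamma_2:\gamma\in\Gamma\}$, which is therefore closed. It is also countable and invariant under conjugation by $\Sigma$.

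Suppose that $d\in D$ lies in a product $G''\neq G$ of simple factors. Since $\Sigma$ projects densely to $G''$, the set $D$ contains the whole $G''$-conjugacy class of $d$. This class is countable only if $d=1$.\ee

\pp(1.3) {\sl The step distributions.}\ \ Let $L$ be a product of simple factors of $G$, let $o$ be a point of its symmetric space, and put $|g|={\rm dist}(o,go)$. Choose a finite set $S\subset L$ such that every point at distance $2$ from $o$ is within distance $1$ of some $s^{-1}o$, $s\in S$. Fix $A$ so large that, for each of the finitely many $L$, we have $e^A\ge4|S|$ and $e^{-A|g|/2}$ is integrable on $L$. Let $\mu=\mu_L$ be the probability measure on $L$ whose density, also written $\mu$, is proportional to $e^{-A|g|}$. It is symmetric, all its moments are finite, and
$$\mu(agb)\le e^{A(|a|+|b|)}\mu(g),\qquad \mu\le C\,\mu*\mu.\eqno(1.3.1)$$
If $G=G'\times G''$, we write $\mu'=\mu_{G'}$ and $\mu''=\mu_{G''}$; the latter is a point mass if $G''$ is trivial.

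\pp{\bf (1.4) Lemma.}\ \ {\sl There is a compact set $T\subset L$ such that for all bounded Borel functions $u$ on $L$,
$$\Var_\mu(u)\le C\,\sup_{s\in T}\int|u(sg)-u(g)|^2\,d\mu(g).$$}

\Proof Let $B=\{g:|g|\le2\}$ and $T=S\cup BB^{-1}$, and call the supremum $\eta$. We may assume $\int_Bu\,dg=0$. Since $\mu$ is bounded above and below on $B$,
$$\int_Bu^2\,d\mu\le C\int_{BB^{-1}}\int_B|u(sg)-u(g)|^2\,dg\,ds\le C\eta.$$
For $g\notin B$ there is $s\in S$ with $|sg|\le|g|-1$, hence with $\mu(g)\le e^{-A}\mu(sg)$. For this $s$ we use $u(g)^2\le2|u(sg)-u(g)|^2+2u(sg)^2$. Integration gives
$$\int_{L-B}u^2\,d\mu\le2|S|\eta+2|S|e^{-A}\int_Lu^2\,d\mu,$$
and $2|S|e^{-A}\le\frac12$.\ee

\medskip

The next result is known as the strong spectral gap property.

\pp{\bf (1.5) Theorem} (\cite{Bek} for $L=G$; \cite{KM}, Theorem 1.12 and \cite{KS}, \S 1 in general).\ \ {\sl If $\Sigma$ is irreducible and $L\ne\{1\}$ is a product of simple factors of $G$, then $L$ has no almost invariant vectors in the space $L_0^2(Z)$ of functions of mean zero. In particular, averaging over $\mu_L$ has norm $\rho<1$ on $L^2_0(Z)$.}\ee

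\pp(1.6) Let $L$ be a product of simple factors of $G\times\{1\}$ or of $\{1\}\times G$. The operator $\pi(\mu_L)$ is a self-adjoint contraction, and $\mu_L*\mu_L$ has full support in $L$. Hence $\pi(\mu_L)^{2n}$ converges strongly to the projection $\Pi_L$ onto the $L$-invariant vectors.

\pp{\bf (1.7) Lemma.}\ \ {\sl The group $\Gamma$ is a lattice in each of the following cases:

(a) $\Pi_L\neq0$ for every simple factor $L$ of $G\times G$;

(b) $\Pi_{\{1\}\times G}\ne0$ and $\Gamma_1$ is dense.}

\Proof (a) Let $f\ne0$ be $L$-invariant. Sum the translates of $|f|$ by a countable dense subgroup of $G\times G$, with positive summable weights. The result $q\in L^2(X)$ is $L$-invariant, as $L$ is normal, and it is positive almost everywhere. If $u\ge0$ is non-zero, then $\Pi_Lu\ge0$ by (1.6), and $\langle\Pi_Lu,q\rangle=\langle u,q\rangle>0$. Applying the commuting projections $\Pi_L$ one after the other, we obtain a non-zero vector invariant under $G\times G$. So the constants lie in $L^2(X)$.

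(b) An invariant vector lifts to a function of the first variable that is left invariant under $\Gamma_1$. It is therefore constant.\ee

\head{2. A variance inequality -- proof of proposition 1}

\noindent We keep the hypotheses of proposition 1 and fix $\gamma$ as in its statement. Let $d\neq1$ be the $G'$-component of $\gamma_1^{-1}\gamma_2$, and write $c_\gamma(h)=(c'(h),c''(h))\in G'\times G''$.

\pp{\bf (2.1) Lemma.}\ \ {\sl There are an integer $r$ and non-empty bounded open sets $O',U\subset G'$ with the following property: under the map
$$(h_1,\dots,h_r)\mapsto(h_1^{-1}dh_1)\cdots(h_r^{-1}dh_r),$$
the image of $O'^r$ contains $U$, and the image of Haar measure on $O'^r$ dominates a positive multiple of Haar measure on $U$.}

\Proof It suffices to find a point at which the map is a submersion. Let $\g'$ be the Lie algebra of $G'$, and for a conjugate $c$ of $d$ put $W(c)=(\Ad c-1)\g'$. At a point with $h_j^{-1}dh_j=c_j$, the image of the differential, translated to $\g'$, is
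$$\sum_j\Ad(c_1\cdots c_{j-1})W(c_j).$$
Since $\Ad(a)W(c)=W(aca^{-1})$, the $c_j$ can be chosen successively so that the summands are any prescribed spaces $W(c)$. These spaces span a non-zero ideal, which is $\g'$.\ee

\pp{\bf (2.2) Notation.}\ \ For a bounded Borel function $u$ on $G'$, put $\|u\|_0=\Var_{\mu'}(u)^{1/2}$ and $\tau_cu(g)=u(cg)$. Then $\tau_{ab}=\tau_b\tau_a$, and by (1.3.1), $\tau_c$ has norm at most $e^{A|c|/2}$, both for $\|\cdot\|_0$ and on $L^2(\mu')$. Let $\Omega=Z\times G''$, with the measure $d\omega=dz\times\mu''$.

\medskip

The following lemma deals with a single step of the walk.

\pp{\bf (2.3) Lemma.}\ \ {\sl Let $f$ be a bounded Borel function on $X$, and $w\in G'$. For $\omega=(z,b)\in\Omega$ and $g\in G'$, put $u_\omega(g)=f(x(z,wgb))$, and let $\theta=\int u_\omega\,d\omega$. Then
$$\|\theta\|_0^2\le C\int_\Omega\|u_\omega-\theta\|_0^2\,d\omega,$$
with $C$ independent of $f$ and $w$.}

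\Proof Call the integral on the right $\varepsilon^2$. For $c\in G'$ put
$$\varphi(c)=\|\tau_c\theta-\theta\|_0,\qquad\psi(c)=\int(\tau_c\theta-\theta)\,d\mu'.$$
Then $\int|\tau_c\theta-\theta|^2d\mu'=\varphi(c)^2+\psi(c)^2$. By (1.4), it is enough to show that $\varphi$ and $\psi$ are $O(\varepsilon)$ on every compact set. We proceed in three steps.

\smallskip

(2.3.1) {\sl $\varphi$ is small on average over conjugates of $d$.} For $h\in G$ and $b\in G''$, let $u_{h,b}(g)=f(\Gamma(hw^{-1},hgb))$. This is $u_\omega$ for $\omega=(\Sigma hw^{-1},b)$. So $e(h,b)=\|u_{h,b}-\theta\|_0$ depends only on $(\Sigma h,b)$, and the integral of $e^2$ over $\Omega$ is $\varepsilon^2$. By (1.1.2),
$$u_{h,b}=\tau_{c'(h)}\,u_{\gamma_1h,\,c''(h)b},$$
and therefore
$$\varphi(c'(h))\le e^{A|c'(h)|/2}\,e(\gamma_1h,c''(h)b)+e(h,b).$$
Let $O=O'\times O''$, with $O''\subset G''$ non-empty, bounded and open. Square the last inequality, and integrate over $b$ with respect to $\mu''$ and over $h\in O$. The functions $c',c''$ are bounded on $O$, so (1.3.1) disposes of the shift by $c''(h)$. Moreover, $O$ and $\gamma_1O$ map to $Z$ with bounded multiplicity. We get
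$$\int_{O'}\varphi(h^{-1}dh)^2\,dh\le C\varepsilon^2.$$

(2.3.2) {\sl $\varphi$ is small on compact sets.} From (2.2) we have
$$\varphi(ab)\le e^{A|b|/2}\varphi(a)+\varphi(b),\qquad\varphi(a^{-1})\le e^{A|a|/2}\varphi(a).$$
Together with (2.1) and (2.3.1), this gives $\int_U\varphi^2\le C\varepsilon^2$. Choose a neighbourhood $V$ of $1$ and a non-empty open set $U_0$ with $VU_0\subset U$. For $g\in V$ and $a\in U_0$ we have $\varphi(g)\le C(\varphi(ga)+\varphi(a))$. Averaging over $a$ shows that $\varphi\le C\varepsilon$ on $V$. Every compact set lies in a power of $V$, since $G'$ is connected.

\smallskip

(2.3.3) {\sl $\psi$ is small on compact sets.} We have $\psi(1)=0$ and
$$|\psi(ab)-\psi(a)-\psi(b)|=\Big|\int\tau_b\big(\tau_a\theta-\theta-\psi(a)\big)\,d\mu'\Big|\le e^{A|b|/2}\varphi(a).$$
Thus on any fixed compact set, $\psi$ is additive up to $O(\varepsilon)$. It follows that $\psi(h^{-1}dh)=\psi(d)+O(\varepsilon)$ for $h\in O'$, and hence that $\psi=r\psi(d)+O(\varepsilon)$ on $U$. For $g\in V$ and $a\in U_0$, we obtain $\psi(g)=\psi(ga)-\psi(a)+O(\varepsilon)=O(\varepsilon)$. This extends to the powers of $V$.\ee

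\pp(2.4) {\sl Proof of proposition 1.}\ \ Write $w_k=g_1\cdots g_k$ with independent $g_i$ of law $\mu'$. Let $P$ denote averaging over $\mu'$, where $G'$ acts on $X$ through the second factor of $G\times G$. For $0\le k\le n$, put $f_k=P^{n-k}f$ and
$$M_k=f_k(x(z,w_kb)),\qquad\Theta_k=\E[M_k\mid g_1,\dots,g_k],\qquad\Psi_k=M_k-\Theta_k.$$
All three sequences are martingales for the filtration generated by $(z,b,g_1,\dots,g_k)$. Apply (2.3) to $f_{k+1}$ and $w=w_k$, and take expectations. The result is
$$\E(\Theta_{k+1}-\Theta_k)^2\le C\,\E(\Psi_{k+1}-\Psi_k)^2.$$
Since $\Theta_0$ is constant, summing over $k$ gives $\Var\Theta_n\le C\,\E\Psi_n^2$. Finally, $\Var M_n=\Var\Theta_n+\E\Psi_n^2$, and $\E\Psi_n^2$ is the expected conditional variance in the statement.\ee

\head{3. Several simple factors -- proof of proposition 2}

\noindent(3.1) In this section $\Sigma$ is irreducible, $\Gamma\not\subset\Delta(G)$, and $G=G'\times G''$ with $G'$ simple and $G''\ne\{1\}$. By (1.2), proposition 1 applies. We let $G'$ act on $X$ through the second factor, and put
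$$m_{k,l}=m_{\mu'^{*k}\times\mu''^{*l}}.$$
A probability measure $\lambda$ on $G\times G$ acts on measures by $m\mapsto m\lambda$, and on functions by $\lambda f(x)=\int f(xg)\,d\lambda(g)$. Let $Q_1$ and $Q_2$ be the copies of $\mu''$ in the first and the second factor. They commute with each other and with $G'$. By (1.1.1) and the symmetry of $\mu''$,
$$m_{k,l}\,Q_1=m_{k,l}\,Q_2=m_{k,l+1},\qquad m_{k,l}\,\mu'=m_{k+1,l}.\eqno(3.1.1)$$
For a bounded function $f$, let $v_i(f)=Q_i(f^2)-(Q_if)^2$ be its local variance under $Q_i$.

\pp{\bf (3.2) Lemma.}\ \ {\sl For all $k$ and all bounded Borel functions $f$,
$$\Var_{m_{k,1}}(f)\le C\int\big(v_1(f)+v_2(f)\big)\,dm_{k,0}.$$}

\Proof Fix $w\in G'$, and put $u_i(z)=Q_if(x(z,w))$ and $e_i=\int v_i(f)(x(z,w))\,dz$. By proposition 1, it suffices to bound the variance of $F(z,b)=f(x(z,wb))$ on $\Omega$ by $C(e_1+e_2)$. This variance equals $e_2+\Var(u_2)$.

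By (1.1.1), $x(z,wb)=x(zb,w)\cdot(b^{-1},1)$, and the map $(z,b)\mapsto(zb,b^{-1})$ preserves $d\omega$. Therefore
$$\int_\Omega|F(z,b)-u_2(z)|^2d\omega=e_2,\qquad\int_\Omega|F(z,b)-u_1(zb)|^2d\omega=e_1,$$
and $u_1,u_2$ have the same mean, which we may take to be zero. With $\rho$ as in (1.5) for $L=G''$, we find
$$2(e_1+e_2)\ge\int_\Omega|u_2(z)-u_1(zb)|^2d\omega\ge\|u_1\|^2+\|u_2\|^2-2\rho\|u_1\|\|u_2\|\ge(1-\rho^2)\|u_2\|^2.\eqno\Box$$

\pp{\bf (3.3) Lemma.}\ \ {\sl For $t\ge1$, let $\beta_t=\frac1{t+1}\sum_{i+j=t}Q_1^iQ_2^j$. Then $m_{k,1}\beta_t=m_{k,t+1}$, and for all $k$ and all bounded Borel functions $f$,
$$\Var_{m_{k,1}}(\beta_tf)\le\frac Ct\,\Var_{m_{k,t+1}}(f).$$}

\Proof The first claim follows from (3.1.1). For the second, assume that $m_{k,t+1}(f)=0$, and put $a_i=\int(Q_1^if)^2\,dm_{k,t+1-i}$. The local variance $v_1$ is convex and commutes with the second factor of $G\times G$, so $v_1(Q_2u)\le Q_2v_1(u)$ for every $u$. For $i+j=t$, (3.1.1) now gives
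$$\int v_1(Q_1^iQ_2^jf)\,dm_{k,0}\le\int v_1(Q_1^if)\,dm_{k,j}=a_i-a_{i+1}.$$
Averaging over $i$ and using convexity again, we get $\int v_1(\beta_tf)\,dm_{k,0}\le a_0/(t+1)$. The same bound holds for $v_2$. Apply (3.2) to $\beta_tf$.\ee

\pp(3.4) {\sl Divergences.}\ \ For probability measures $q,r$ on $X$, we use the Hellinger distance, the relative entropy and the $\chi^2$-divergence:
$$H(q,r)^2=\int(\sqrt{dq}-\sqrt{dr})^2,\quad\KL(q,r)=\int\log\frac{dq}{dr}\,dq,\quad\chi^2(q,r)=\int\Big(\frac{dq}{dr}-1\Big)^2dr.$$
Recall that $H$ is a metric, that $H^2$ is convex in each variable, and that $H^2\le\KL$ and $H^2\le\chi^2$. If $q\le Rr$, a pointwise comparison of the integrands (for $\KL$, in the form $y\log y-y+1$) gives
$$\chi^2(q,r)\le4R\,H(q,r)^2,\qquad\KL(q,r)\le C(1+\log R)\,H(q,r)^2.\eqno(3.4.1)$$
For a probability measure $m$ on $X$ and a probability measure $\lambda$ on $G\times G$, put
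$$I(m,\lambda)=\int\KL(mg,m\lambda)\,d\lambda(g).$$
This is the mutual information of $g$ and $xg$, where $x$ and $g$ are independent with laws $m$ and $\lambda$. The chain rule for mutual information, applied to $(g_1,g_2)$ and $xg_1g_2$, reads
$$I(m,\lambda_1*\lambda_2)=I(m,\lambda_1)+I(m\lambda_1,\lambda_2).\eqno(3.4.2)$$
Finally, let $\delta(m)=\sup\{H(ms,m):s\in G',\ |s|\le1\}$.

\pp{\bf (3.5) Lemma.}\ \ {\sl For $m=m_{k,l}$ with $k\ge1$, we have $C^{-1}\delta(m)^2\le I(m,\mu')\le C\delta(m)^2$.}

\Proof For $|s|\le1$ and any $g\in G'$,
$$H(ms,m)^2=H(msg,mg)^2\le2\KL(msg,m\mu')+2\KL(mg,m\mu').$$
Integrating over $g$ and using (1.3.1) gives the lower bound.

Every $g\in G'$ is a product of at most $|g|+1$ elements $s$ with $|s|\le1$, so $H(mg,m)\le(|g|+1)\delta(m)$. By convexity, $H(mg,m\mu')^2\le C(|g|+1)^2\delta(m)^2$. Since $k\ge1$, (1.3.1) shows that $mg\le Ce^{A|g|}m\mu'$. Hence $\KL(mg,m\mu')\le C(|g|+1)^3\delta(m)^2$ by (3.4.1), and the upper bound follows by integration.\ee

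\pp{\bf (3.6) Lemma.}\ \ {\sl There is a $t$ such that $I(m_{k,t+1},\mu')\le\frac12I(m_{k,1},\mu')$ for all $k\ge1$.}

\Proof Let $m=m_{k,1}$. We have $\chi^2(q,r)=\sup_f(q(f)-r(f))^2/\Var_r(f)$, so (3.3) implies $\chi^2(q\beta_t,m\beta_t)\le\frac Ct\chi^2(q,m)$ for every $q$. Take $q=ms$ with $s\in G'$ and $|s|\le1$. Then $q\le e^Am$ and $q\beta_t=m\beta_ts$. By (3.4.1),
$$H(m\beta_ts,m\beta_t)^2\le\chi^2(q\beta_t,m\beta_t)\le\frac Ct\,H(ms,m)^2.$$
Thus $\delta(m_{k,t+1})^2\le\frac Ct\delta(m_{k,1})^2$. Apply (3.5) and take $t$ large.\ee

\pp(3.7) {\sl Proof of proposition 2.}\ \ Fix $t$ as in (3.6). Put $m=m_{1,1}$, $\beta=\beta_t$ and $\alpha_n=\mu'^{*n}$. For $(a,b)\in G''\times G''$ we have $m\cdot(a,b)\le e^{A(|a|+|b|)}m$ by (1.1.1) and (1.3.1). Therefore
$$J:=I(m,\beta)\le\int\KL(mg,m)\,d\beta(g)<\infty.$$
By (3.4.2),
$$I(m,\alpha_n)=\sum_{k=1}^nI(m_{k,1},\mu'),\qquad I(m\beta,\alpha_n)=\sum_{k=1}^nI(m_{k,t+1},\mu').$$
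The first sum is finite by (3.5), and the second is at most half of it by (3.6). As $\alpha_n$ and $\beta$ commute, two further applications of (3.4.2) give
$$I(m,\alpha_n)\le I(m,\alpha_n*\beta)=J+I(m\beta,\alpha_n)\le J+\tfrac12I(m,\alpha_n).$$
Hence $I(m,\alpha_n)\le2J$ for all $n$.

Let $p$ and $p_n$ be the densities of $m$ and $m\alpha_n$ with respect to Haar measure. Jensen's inequality gives $\KL(q,r)\ge-2\log\int\sqrt{dq\,dr}$, and after a second application,
$$2J\ge I(m,\alpha_n)\ge-2\log\big\langle\pi(\mu')^n\sqrt p,\sqrt{p_n}\big\rangle.$$
So $\|\pi(\mu')^n\sqrt p\|\ge e^{-J}$ for all $n$, and $\Pi_{\{1\}\times G'}\neq0$ by (1.6). The simple factor $G'$ was arbitrary, and the hypotheses are symmetric in the two copies of $G$. We conclude by (1.7a).\ee

\head{4. Algebraic traces}

\noindent(4.1) In this section and the next, $G$ is simple and $\Gamma_1$ is dense. A dense subgroup of $G$ contains a finitely generated dense subgroup (\cite{BG}), the lattice $\Sigma$ is finitely generated, and a discrete group containing a lattice is a lattice. So for the proof of proposition 3 we may, and do, assume that $\Gamma$ is finitely generated.

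By Borel's density theorem, a subgroup of $G$ containing $\Sigma$ is discrete or dense. We claim that $\Gamma_2$ is dense. The discrete group $\Gamma\cap(G\times\{1\})$ is normalized by $\Gamma_1$, hence trivial, so $\Gamma\cong\Gamma_2$. If $\Gamma_2$ were discrete, $\Delta(\Sigma)$ would have finite index in $\Gamma$, and $\Gamma_1$ would be discrete.

Let ${\cal B}$ be the quotient of $G$ by a minimal parabolic subgroup, with its Lebesgue measure class. We use two standard facts.

\smallskip

(4.1.1) If $\Gamma$ acts continuously on a compact metric space $M$, there is a measurable $\Gamma$-equivariant map ${\cal B}\times{\cal B}\to\Prob(M)$. Likewise, there is a $\Sigma$-equivariant map ${\cal B}\to\Prob(M)$ (\cite{Zim}, 4.3.7 and 4.3.9).

\smallskip

(4.1.2) Every measurable $\Sigma$-equivariant map from ${\cal B}\times{\cal B}$ to a separable metric space on which $\Sigma$ acts by isometries is essentially constant (\cite{BF}, \S 2). In particular, $\Sigma$ is ergodic on ${\cal B}\times{\cal B}$.

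\smallskip

\noindent Below, $F$ is a finite extension of some $\Q_\ell$, and $\Sigma$ is identified with $\Delta(\Sigma)$.

\pp{\bf (4.2) Lemma} ({\sl cf.} \cite{DH}, \S 3).\ \ {\sl Let $\varrho:\Gamma\to GL(n,F)$ be a representation whose image has connected semisimple Zariski closure. If $\varrho(\Sigma)$ is bounded, then so is $\varrho(\Gamma)$.}

\Proof Suppose not. After enlarging $F$, there is an absolutely irreducible summand $W$ of $F^n$ on which $\Gamma$ is unbounded. It acts on $W$ with determinant one, and all its subgroups of finite index are irreducible on $W$. By Furstenberg's lemma (\cite{Zim}, 3.2.2), $\Gamma$ fixes no probability measure on ${\bf P}(W)$.

On the other hand, the bounded group $\varrho(\Sigma)$ preserves a compatible metric on $\Prob({\bf P}(W))$. So the map given by (4.1.1) is constant by (4.1.2), and its value is fixed by $\Gamma$.\ee

\pp{\bf (4.3) Lemma.}\ \ {\sl Let $\varrho:\Gamma\to PGL(2,F)$ be a homomorphism with $\varrho(\Sigma)$ Zariski dense. Then $\varrho(\Sigma)$ is bounded.}

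\Proof Suppose not. Then $\Sigma$ has no finite orbit on the set ${\cal T}$ of vertices of the Bruhat--Tits tree. By Zariski density, it has none on $M={\bf P}^1(F)$ either. Let $\varphi:{\cal B}\times{\cal B}\to\Prob(M)$ and $\psi:{\cal B}\to\Prob(M)$ be as in (4.1.1), and put
$$\kappa(\xi,\eta)=\psi(\xi)+\psi(\eta)+\varphi(\xi,\eta).$$
Restrict $\kappa\times\kappa\times\kappa$ to the triples of distinct points, and push it forward by the median map. This gives a $\Sigma$-equivariant map ${\cal B}\times{\cal B}\to\ell^1({\cal T})$. It is constant by (4.1.2), hence zero. So $\kappa(\xi,\eta)$ is almost always supported on at most two points.

The cardinality of $\supp\psi(\xi)$ is essentially constant. If it were two, the support itself would be constant, hence a $\Sigma$-invariant pair. So $\psi$ can be viewed as a map ${\cal B}\to M$. The set where $\psi(\xi)=\psi(\eta)$ is invariant, and it is not conull because $\Sigma$ has no fixed point in $M$. Hence it is null, which means that the image of Lebesgue measure under $\psi$ has no atoms. It follows that $\supp\varphi(\xi,\eta)\subset\{\psi(\xi),\psi(\eta)\}$ almost everywhere.

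By ergodicity, one of these two points almost always belongs to the support. Since $\Gamma_1$ and $\Gamma_2$ are both dense, we may assume that it is $\psi(\xi)$. For $\gamma\in\Gamma$, equivariance of $\varphi$ gives
$$\varrho(\gamma)\psi(\xi)\in\{\psi(\gamma_1\xi),\psi(\gamma_2\eta)\}.$$
As there are no atoms, the second possibility occurs only on a null set. Thus $\varrho(\gamma)\psi(\xi)=\psi(\gamma_1\xi)$ for almost all $\xi$.

Choose disjoint open sets $U_1,U_2,U_3\subset M$ such that the sets $A_i=\psi^{-1}(U_i)$ have positive measure, and all triples in $U_1\times U_2\times U_3$ have the same median $v$. There is a neighbourhood $V$ of $1$ in $G$ such that $gA_i\cap A_i$ has positive measure for all $g\in V$ and $i=1,2,3$. If $\gamma_1\in V$, then $\varrho(\gamma)U_i$ meets $U_i$ for each $i$, so $\varrho(\gamma)$ fixes $v$. Such $\gamma$ generate $\Gamma$, because $\Gamma_1$ is dense in the connected group $G$. Hence $\Sigma$ fixes $v$, a contradiction.\ee

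\pp{\bf (4.4) Proposition.}\ \ {\sl The Lie algebra $\g$ of $G$ has a basis in which all elements of $\Ad(\Gamma_1)$ have algebraic entries.}

\Proof By Vinberg's theorem \cite{Vin}, the adjoint representation of a Zariski dense subgroup of $G$ can be written over the field generated by its traces. So it suffices to show that these traces are algebraic. Suppose that $y={\rm tr}\Ad(\gamma_1)$ is transcendental for some $\gamma\in\Gamma$.

If $G\not\cong PSL(2,\R)$, rigidity provides a basis of $\g$ in which $\Ad(\Sigma)$ has algebraic entries (\cite{Rag}, Ch.\ VII; \cite{GR}; \cite{Mar}, Ch.\ IX). In that case we use this basis, and choose a prime $\ell$ above which all these entries are integral. If $G=PSL(2,\R)$, we take any basis and any $\ell$.

Let $E\subset\R$ be a finitely generated field containing the entries of $\Ad(\Gamma_1)$, and in the second case also those of the matrices in $\Gamma_1$. Extend $y$ to a transcendence basis of $E$, and map this basis to algebraically independent elements of $\Q_\ell$ in such a way that $|y|_\ell>1$. This extends to an embedding of $E$ into a finite extension $F$ of $\Q_\ell$. We obtain a representation $\varrho$ of $\Gamma$ over $F$, whose image has connected semisimple Zariski closure. It is unbounded, since $\varrho(\gamma)$ has trace of absolute value greater than one. But $\varrho(\Sigma)$ is bounded, by the choice of $\ell$ in the first case and by (4.3) in the second. This contradicts (4.2).\ee

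\head{5. One simple factor -- proof of proposition 3}

\noindent By (4.4), the following theorem applies to $\Lambda=\Gamma_1$.

\pp{\bf (5.1) Theorem} (Boutonnet, Ioana, Salehi Golsefidy \cite{BISG}, Theorem A).\ \ {\sl Let $\Lambda$ be a countable dense subgroup of a connected simple Lie group $G$, such that $\Ad(\Lambda)$ has algebraic entries in some basis. For every non-empty bounded open set $B\subset G$, there are a finite set $\Lambda_0\subset\Lambda$ and a constant $C$ such that all bounded Borel functions $u$ on $G$ satisfy
$$\inf_{a\in\R}\int_B|u(h)-a|^2\,dh\le C\sum_{s\in\Lambda_0}\int_B|u(sh)-u(h)|^2\,dh.\eqno\Box$$}

\pp{\bf (5.2) Notation.}\ \ Since $\Gamma$ is discrete and $\Gamma_1$ is dense, $\Gamma\not\subset\Delta(G)$. So proposition 1 applies with $G'=G$ and $G''=\{1\}$. Put $\mu=\mu_G$ and $m_n=m_{\mu^{*n}}$, and let $G$ act on $X$ through the second factor.

Fix $n$ and a Borel function $f$ on $X$ with $|f|\le1$, and let $P,f_k,M_k,\Psi_k$ be as in (2.4). Put $V_k=\Var M_k$. The sequences $V_k$ and $\E\Psi_k^2$ are increasing, and for $j\le k$,
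$$V_k\le C\,\E\Psi_k^2,\qquad\E(\Psi_k-\Psi_j)^2\le V_k-V_j.\eqno(5.2.1)$$
The first inequality is proposition 1. The second holds because $\Psi_k-\Psi_j$ is an orthogonal projection of $M_k-M_j$.

The point $y_k=zw_k$ is uniformly distributed in $Z$. We fix a bounded open set $B\subset G$ whose image $Z_0$ in $Z$ has measure at least $\frac78$.

\pp{\bf (5.3) Lemma.}\ \ {\sl For $k<n$, we have $\E\Psi_k^2\le C(V_{k+1}-V_k)+2\,\E[\Psi_k^2\,;\,y_k\notin Z_0]$.}

\Proof Let $v(x)=\int|f_{k+1}(xg)-f_k(x)|^2\,d\mu(g)$, so that $m_k(v)=V_{k+1}-V_k$. Comparing both $f_k(xc)$ and $f_k(x)$ with $f_{k+1}(xcg)$, and using (1.3.1), we get
$$|f_k(xc)-f_k(x)|^2\le2v(xc)+2e^{A|c|}v(x).\eqno(5.3.1)$$
Fix the value $w$ of $w_k$, and put $\xi(h)=\Gamma(hw^{-1},h)$ and $u(h)=f_k(\xi(h))$. Thus $\xi(h)=x(z,w)$, where $zw=\Sigma h$. By (1.1.2), $\xi(h)=\xi(\gamma_1h)\cdot c_\gamma(h)$ for every $\gamma\in\Gamma$. For finitely many $\gamma$ and for $h\in B$, the elements $c_\gamma(h)$ are bounded. Hence (5.1) and (5.3.1) give
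$$\inf_a\int_B|u-a|^2\,dh\le C\int_Zv(x(z,w))\,dz,\eqno(5.3.2)$$
with $C$ independent of $w$.

Given $w$, the variable $\Psi_k$ is a function $\psi$ of $y_k$. It has mean zero on $Z$, and it differs from $u$ by a constant. Let $a$ be its mean over $Z_0$. Then $\vol(Z_0)\,a=-\int_{Z-Z_0}\psi$, so $\vol(Z_0)\,a^2\le\int_{Z-Z_0}\psi^2$. Therefore
$$\int_Z\psi^2\le\int_{Z_0}|\psi-a|^2+2\int_{Z-Z_0}\psi^2.$$
The first term on the right is bounded by (5.3.2). Now average over $w$.\ee

\medskip

The last term of (5.3) accounts for the cusps of $Z$. We remove it by going back in time.

\pp{\bf (5.4) Lemma.}\ \ {\sl Let $\rho$ be as in (1.5) for $L=G$. There is a constant $\lambda<1$ such that $V_j\le\lambda\,(V_{k+1}+\rho^{k-j})$ for $0\le j\le k<n$.}

\Proof Given $z,g_1,\dots,g_j$, the probability that $y_k\notin Z_0$ is $\vol(Z-Z_0)+r(y_j)$, for a function $r$ of norm at most $\rho^{k-j}$ in $L^2(Z)$. Since $|\Psi_j|\le2$,
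$$\E[\Psi_j^2\,;\,y_k\notin Z_0]\le\tfrac18\E\Psi_j^2+4\rho^{k-j}\le\tfrac18\E\Psi_k^2+4\rho^{k-j}.$$
Insert $\Psi_k^2\le2(\Psi_k-\Psi_j)^2+2\Psi_j^2$ in the last term of (5.3). With (5.2.1), this gives
$$\E\Psi_k^2\le C(V_{k+1}-V_j)+\tfrac12\E\Psi_k^2+16\rho^{k-j}.$$
Hence $V_j\le V_k\le C(V_{k+1}-V_j+\rho^{k-j})$, and we can take $\lambda=C/(1+C)$.\ee

\pp(5.5) {\sl Proof of proposition 3.}\ \ Iterate (5.4), starting from $j=2$ and taking $k-j=\lfloor\sqrt n\rfloor$ each time. As $V_k\le1$, we find $V_2\le Ce^{-2c\sqrt n}$ for some constant $c>0$.

We have $m_{n-1}(f)=m_1(f_2)$ and $m_n(f)=m_2(f_2)$, and $m_1\le Cm_2$ by (1.3.1). So
$$|m_{n-1}(f)-m_n(f)|\le C\int|f_2-m_2(f_2)|\,dm_2\le C\sqrt{V_2}\le Ce^{-c\sqrt n}.$$
This is uniform in $f$ and summable in $n$. Hence $m_n$ converges in total variation to a probability measure. The limit has a density $p\in L^1(X)$, and $Pp=p$.

The function $q=\min(p,1)$ is a non-zero element of $L^2(X)$. By concavity, $Pq\le q$. Both sides have the same integral, so $Pq=q$. Thus $\Pi_{\{1\}\times G}\ne0$, and $\Gamma$ is a lattice by (1.7b).\ee

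\head{6. Fibre products -- proof of the theorem and of proposition 4}

\noindent(6.1) {\sl Proof of part (ii).}\ \ Let $\Sigma$ be irreducible, and suppose that $\Gamma$ is not a lattice. If $G$ is not simple, then $\Gamma\subset\Delta(G)$ by proposition 2. So $\Delta(\Sigma)=\Sigma_{\{1\}}$ has finite index in $\Gamma$.

If $G$ is simple, neither projection is dense, by proposition 3 and symmetry. So $\Gamma_1$ and $\Gamma_2$ are discrete, and they contain $\Sigma$ with finite index. Hence $\Gamma\cap(\Sigma\times\Sigma)$ has finite index in $\Gamma$. As it contains $\Delta(\Sigma)$, it equals $\Sigma_N$ for the normal subgroup $N=\{\tau\in\Sigma:(1,\tau)\in\Gamma\}$. The index of $N$ is infinite, because $\Gamma$ is not a lattice. If $G$ has rank at least two, then $N=\{1\}$ by Margulis's normal subgroup theorem (\cite{Mar}, Ch.\ IV).\ee

\pp(6.2) {\sl Proof of part (i).}\ \ Say that $\Gamma_1$ is dense. If $\Sigma$ is irreducible, the claim follows from (ii), since a finite extension of $\Sigma_N$ has discrete projections.

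In general, there is a decomposition $G=\prod_jG_j$ such that $\Sigma$ contains a product of irreducible lattices $\Sigma_j\subset G_j$ (\cite{Rag}, 5.22). The discrete group $\Gamma^{(j)}=\Gamma\cap(G_j\times G_j)$ contains $\Delta(\Sigma_j)$ and is normal in $\Gamma$. The closure of its first projection is normalized by $\Gamma_1$, hence by $G$. It contains $\Sigma_j$, so it equals $G_j$. By the irreducible case, $\Gamma^{(j)}$ is a lattice in $G_j\times G_j$. Thus $\Gamma$ contains the lattice $\prod_j\Gamma^{(j)}$.\ee

\pp(6.3) {\sl Proof of proposition 4.}\ \ Let $G$ be the identity component of the product of the non-compact groups ${\bf H}(k_v)$, for $v$ archimedean. Every archimedean $v$ has two extensions to $K$, both with completion $k_v$. So, after intersecting with identity components, ${\bf H}({\cal O}_K)$ becomes a lattice in $G\times G$ on which both projections are injective, and ${\bf H}({\cal O}_k)$ becomes $\Delta(\Sigma)$ for an irreducible lattice $\Sigma$ in $G$.

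Apply part (ii) of the theorem to an intermediate group. If it is a lattice, it has finite index in ${\bf H}({\cal O}_K)$. Otherwise it contains some $\Sigma_N$ with finite index, and $N=\{1\}$ because the first projection is injective.\ee

{\footnotesize
\begin{thebibliography}{99}

\bibitem{BF} U.\ Bader and A.\ Furman, {\sl Boundaries, rigidity of representations, and Lyapunov exponents}, Proc.\ ICM Seoul 2014, vol.\ III, 71--96.

\bibitem{BGL} U.\ Bader, T.\ Gelander and A.\ Levit, {\sl Spectral gap for products and a strong normal subgroup theorem}, preprint (2024).

\bibitem{BL} H.\ Bass and A.\ Lubotzky, {\sl Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture}, Ann.\ of Math.\ {\bf 151} (2000), 1151--1173.

\bibitem{Bek} M.\ B.\ Bekka, {\sl On uniqueness of invariant means}, Proc.\ Amer.\ Math.\ Soc.\ {\bf 126} (1998), 507--514.

\bibitem{BM} Y.\ Benoist and S.\ Miquel, {\sl Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math.\ J.\ {\bf 169} (2020), 1485--1539.

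\bibitem{BISG} R.\ Boutonnet, A.\ Ioana and A.\ Salehi Golsefidy, {\sl Local spectral gap in simple Lie groups and applications}, Invent.\ Math.\ {\bf 208} (2017), 715--802.

\bibitem{BG} E.\ Breuillard and T.\ Gelander, {\sl On dense free subgroups of Lie groups}, J.\ Algebra {\bf 261} (2003), 448--467.

\bibitem{BFML} N.\ Brody, D.\ Fisher, M.\ Mj and W.\ van Limbeek, {\sl Greenberg--Shalom's commensurator hypothesis and applications}, arXiv:2308.07785.

\bibitem{CV} I.\ Chatterji and T.\ N.\ Venkataramana, {\sl Discrete linear groups containing arithmetic groups}, preprint (2009).

\bibitem{DGK} J.\ Danciger, F.\ Gu\'eritaud and F.\ Kassel, {\sl Combination theorems in convex projective geometry}, preprint (2024).

\bibitem{DH} S.\ Dey and S.\ Hurtado, {\sl Irreducible groups and ergodicity in the boundary}, arXiv:2512.12141.

\bibitem{ES} B.\ Efron and C.\ Stein, {\sl The jackknife estimate of variance}, Ann.\ Statist.\ {\bf 9} (1981), 586--596.

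\bibitem{GR} H.\ Garland and M.\ S.\ Raghunathan, {\sl Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups}, Ann.\ of Math.\ {\bf 92} (1970), 279--326.

\bibitem{KV} V.\ A.\ Kaimanovich and A.\ M.\ Vershik, {\sl Random walks on discrete groups: boundary and entropy}, Ann.\ Probab.\ {\bf 11} (1983), 457--490.

\bibitem{KS} D.\ Kelmer and P.\ Sarnak, {\sl Strong spectral gaps for compact quotients of products of $PSL(2,\R)$}, J.\ Eur.\ Math.\ Soc.\ {\bf 11} (2009), 283--313.

\bibitem{KM} D.\ Y.\ Kleinbock and G.\ A.\ Margulis, {\sl Logarithm laws for flows on homogeneous spaces}, Invent.\ Math.\ {\bf 138} (1999), 451--494.

\bibitem{Mar} G.\ A.\ Margulis, {\sl Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Rag} M.\ S.\ Raghunathan, {\sl Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{V1} T.\ N.\ Venkataramana, {\sl Zariski dense subgroups of arithmetic groups}, J.\ Algebra {\bf 108} (1987), 325--339.

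\bibitem{V2} T.\ N.\ Venkataramana, {\sl On some rigid subgroups of semisimple Lie groups}, Israel J.\ Math.\ {\bf 97} (1997), 227--237.

\bibitem{Vin} E.\ B.\ Vinberg, {\sl Rings of definition of dense subgroups of semisimple linear groups}, Math.\ USSR Izv.\ {\bf 5} (1971), 45--55.

\bibitem{Zim} R.\ J.\ Zimmer, {\sl Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}}

\end{document}
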